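\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\B{\mathbb B}
\def\F{\mathcal F}
\def\W{\mathcal W}
\def\p{\partial}
\def\e{\epsilon}
\def\Rm{\operatorname{Rm}}
\def\Ric{\operatorname{Ric}}
\def\Vol{\operatorname{Vol}}

\begin{document}
\title{Uniformization of K\"ahler surfaces with bounded entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a contractible complete K\"ahler surface whose volume growth is at most Euclidean. We prove that if Perelman's entropy of $g$ is bounded from below, then $M$ is biholomorphic to $\C^2$. No pointwise condition on the curvature is imposed, and no quantity is assumed to be small. It follows that a complete K\"ahler surface is biholomorphic to $\C^2$ if (i) it has nonnegative scalar curvature and is bi-Lipschitz to $\R^4$; or (ii) it is contractible and has nonnegative Ricci curvature and maximal volume growth.
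\end{abstract}

\maketitle

\section{Introduction}

In \cite{Liu}, Liu showed that a complete K\"ahler manifold with nonnegative bisectional curvature and maximal volume growth is biholomorphic to $\C^n$. For bounded curvature this had been obtained by Chau and Tam \cite{ChauTam}, after the work of Chen, Tang and Zhu \cite{CTZ} on surfaces. These results belong to the uniformization conjecture of Yau \cite{Yau}. For positively curved manifolds without a volume assumption, see the recent preprints \cite{DPS,OpenAI}.

Much less is known when only a trace of the curvature has a sign. The topology then has to be restricted, as the scalar-flat Burns metric on the blow-up of $\C^2$ and the Eguchi-Hanson metric show. One is led to the following:

{\it Question: Let $M$ be a contractible complete K\"ahler manifold which has Euclidean volume growth and satisfies the Euclidean Sobolev inequality. Does nonnegative Ricci curvature, or even nonnegative scalar curvature, force $M$ to be biholomorphic to $\C^n$?}

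Earlier results in this direction require the metric to be nearly Euclidean in some sense. Liu and Sz\'ekelyhidi \cite{LS} obtained $\C^n$ when $\Ric\ge0$ and the asymptotic volume ratio is close to $1$. Hein and LeBrun \cite{HL} proved that an asymptotically Euclidean K\"ahler surface is a blow-up of $\C^2$. Under a lower bound on scalar curvature, Chan, Chen and Lee \cite{CCL} smoothed metrics whose curvature is small in a scale invariant integral norm. In general one cannot expect a model at infinity: by Dai and Zhang \cite{DZ}, tangent cones at infinity need not be unique even for K\"ahler metrics on $\C^2$ with $\Ric\ge0$ and maximal volume growth.

We answer the question in complex dimension two. In fact, the sign of the scalar curvature $R$ matters only through Perelman's entropy \cite{Perelman}. For an open set $\Omega$ in a Riemannian four-manifold $(M,g)$ and $\tau>0$, put
\begin{equation}\label{e-W}
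\W(g,w,\tau)=\int\Big[\tau\big(4|\nabla w|^2+Rw^2\big)-w^2\log w^2-\big(2\log(4\pi\tau)+4\big)w^2\Big]dV,
\end{equation}
$$
\mu(\Omega,g,\tau)=\inf\Big\{\W(g,w,\tau):\ w\in C_c^\infty(\Omega),\ \int w^2dV=1\Big\},
$$
and $\nu(g)=\inf_{\tau>0}\mu(M,g,\tau)$. A manifold is {\it acyclic} if it has the integral homology of a point. Our main result is:

\begin{thm}\label{t-intro-1}
Let $(M,g_0)$ be an acyclic complete K\"ahler surface with $\nu(g_0)>-\infty$. Suppose that $\Vol B(p,r)\le Cr^4$ for some $p\in M$, some $C>0$ and all $r\ge1$. Then $M$ is biholomorphic to $\C^2$.
\end{thm}

This settles both forms of the question for surfaces:

\begin{cor}\label{c-intro-1}
Let $(M,g_0)$ be an acyclic complete K\"ahler surface with nonnegative scalar curvature. Suppose there are $p\in M$ and $C>0$ with
$$
\Vol B(p,r)\le Cr^4,\qquad \Big(\int w^4dV\Big)^{\frac12}\le C\int|\nabla w|^2dV
$$
for all $r\ge1$ and $w\in C_c^\infty(M)$. Then $M$ is biholomorphic to $\C^2$. In particular, a K\"ahler surface with nonnegative scalar curvature which is bi-Lipschitz to $\R^4$ is biholomorphic to $\C^2$.
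\end{cor}

\begin{cor}\label{c-intro-2}
An acyclic complete K\"ahler surface with nonnegative Ricci curvature and maximal volume growth is biholomorphic to $\C^2$.
\end{cor}

Rational acyclicity would not be enough, because $T^*\R P^2$ carries a Ricci-flat ALE K\"ahler metric, see \cite{Suvaina}. The entropy bound cannot be omitted from Theorem \ref{t-intro-1}: the contractible surface of Ramanujam \cite{Ramanujam} is not homeomorphic to $\R^4$, and being affine it has a complete K\"ahler metric of finite volume. We do not know whether the upper volume bound is needed.

The proof uses a K\"ahler-Ricci flow with curvature bounded by $a/t$, a device employed for uniformization with unbounded curvature in \cite{HuangTam,LT1}. The first step is to construct such a flow. Here the topology takes the place of a curvature condition.

\begin{thm}\label{t-intro-2}
For each $Y\ge0$ there is $a=a(Y)$ with the following property. If $(M,g_0)$ is an acyclic complete K\"ahler surface with $\nu(g_0)\ge-Y$, then there is a complete K\"ahler-Ricci flow $g(t)$ on $M\times[0,\infty)$ with $g(0)=g_0$ such that $\nu(g(t))\ge-Y-1$ and
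$$
|\Rm(g(t))|\le\frac at,\qquad \Vol_tB_t(x,\sqrt t)\ge\frac{t^2}a
$$
for all $x\in M$ and $t>0$.
\end{thm}

Here and below the subscript $t$ refers to $g(t)$. Along this flow the Ricci curvature has no sign, so the metric need not decrease, and the method of \cite{ChauTam} for finding the complex structure is not available. We use instead the following result, which holds in every dimension.

\begin{thm}\label{t-intro-3}
Let $g(t)$, $t\in[0,\infty)$, be a complete K\"ahler-Ricci flow with exact K\"ahler forms on a connected manifold $M$ of complex dimension $n$. Suppose there are $a,D\ge1$ and $p\in M$ such that
\begin{enumerate}
\item[(i)] $|\Rm(g(t))|\le a/t$ and $\Vol_tB_t(x,\sqrt t)\ge t^n/a$ for all $x\in M$, $t>0$;
\item[(ii)] $B_0(p,\sqrt t)\subset B_t(p,D\sqrt t)$ for all $t\ge1$.
\end{enumerate}
Then $M$ is biholomorphic to $\C^n$.
\end{thm}

We will show that exactness turns the boundedness in (ii) into a uniform contraction. This exhibits $M$ as a non-autonomous basin of attraction, to which the theorem of Bera and Verma \cite{BV} applies.

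Section \ref{s-liouville} contains a Liouville theorem for ancient solutions, and Section \ref{s-entropy} an entropy estimate for incomplete flows. They are combined in Section \ref{s-flow} to give Theorem \ref{t-intro-2}. Condition (ii) is verified in Section \ref{s-balls}. Theorems \ref{t-intro-3} and \ref{t-intro-1} and the corollaries are proved in Section \ref{s-complex}.

\section{A Liouville theorem}\label{s-liouville}

In this section we show that an acyclic surface leaves no room for singularity models. By a K\"ahler-Ricci flow we mean a smooth solution of $\p_tg=-2\Ric$ which is K\"ahler for a fixed complex structure $J$. The K\"ahler form is $\omega=g(J\cdot,\cdot)$. When K\"ahler metrics converge smoothly in the Cheeger-Gromov sense, the complex structures are parallel and so converge along a subsequence. We always pass to such a subsequence.

An open subset $U$ of an acyclic complex surface $M$ will be called {\it full} if $M\setminus U$ is connected and noncompact. A K\"ahler surface $(N,J,\omega)$, complete or not, will be called {\it admissible} if for each compact $K\subset N$ there are
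\begin{itemize}
\item full open sets $U_i$ in acyclic complex surfaces $(M_i,J_i)$,
\item exact K\"ahler forms $\omega_i$ on $U_i$,
\item smooth embeddings $\phi_i$ of a neighborhood of $K$ into $U_i$,
\end{itemize}
such that $\phi_i^*J_i\to J$ and $\phi_i^*\omega_i\to\omega$ uniformly on $K$. Admissibility is preserved by scaling and, by a diagonal argument, by smooth Cheeger-Gromov limits. The K\"ahler form of an admissible surface is exact, because all its periods vanish.

Topological obstructions to orbifold points have been used before, for instance in \cite{BZ}. The one we need is the following.

\begin{lma}\label{l-cone}
Let $\Gamma\subset U(2)$ be a nontrivial finite group acting freely on $S^3$. Then the flat surface $(\C^2\setminus\{0\})/\Gamma$ is not admissible.
\end{lma}

\begin{proof}
Suppose it is, and apply the definition to $\Sigma=S^3/\Gamma$. Orient $\Sigma$ as the boundary of the quotient of the unit ball, and let $\xi=T\Sigma\cap JT\Sigma$. Fix a large $i$ and identify $\Sigma$ with $\phi_i(\Sigma)$.

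Since $H_3(M_i;\Z)=0$, $\Sigma$ bounds a compact domain $W\subset M_i$. The closed set $M_i\setminus U_i$ is connected, noncompact and disjoint from $\Sigma$. Hence $W\subset U_i$. As $\Sigma$ is a rational homology sphere and $M_i$ is acyclic, the Mayer-Vietoris sequence gives $H_1(W;\Q)=H_2(W;\Q)=0$. Also $H_3(W;\Q)\cong H^1(W,\Sigma;\Q)=0$. So the Euler characteristic and the signature of $W$ are $\chi(W)=1$ and $\sigma(W)=0$.

Next we check that $\p W=\Sigma$ as oriented manifolds. A closed two-form $\beta$ on $\Sigma$ has a primitive $\theta$, and $I(\beta)=\int_\Sigma\theta\wedge\beta$ does not depend on the primitive. By Hodge theory $I$ is continuous in the $L^2$ norm. For the flat K\"ahler form $I$ is positive, so $I(\omega_i|_\Sigma)>0$. On the other hand, $\omega_i$ has a primitive on $W$. By Stokes' theorem $\int_W\omega_i^2=\pm I(\omega_i|_\Sigma)$, where the sign compares the two orientations. The sign is therefore $+$.

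The complex structures $J_i$ and $J$ are uniformly close along $\Sigma$. Hence the complex tangent planes of $\p W$ form a plane field homotopic to $\xi$. Moreover $c_1(M_i)=0$, so the flat line bundle on $\Sigma$ defined by $\det:\Gamma\to U(1)$ has zero first Chern class. The map $c_1:\operatorname{Hom}(\Gamma,U(1))\to H^2(\Sigma;\Z)$ is injective, since $H^1(\Sigma;\R)=0$. Thus $\Gamma\subset SU(2)$.

Let $W'$ be the minimal resolution of the quotient of the closed unit ball by $\Gamma$, and let $k\ge1$ be the number of exceptional curves. Then $c_1(W')=0$, $\chi(W')=k+1$ and $\sigma(W')=-k$. By Gompf \cite[Section 4]{Gompf}, for a compact almost complex four-manifold bounded by a rational homology sphere, the number $c_1^2-2\chi-3\sigma$ depends only on the oriented boundary and on the homotopy class of its field of complex tangent planes. This number is $-2$ for $W$ and $k-2$ for $W'$, which is a contradiction.
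\end{proof}

\begin{lma}\label{l-shrinker}
A complete shrinking gradient K\"ahler-Ricci soliton $(X,g,f)$ of complex dimension $n$ with exact K\"ahler form is the flat $\C^n$.
\end{lma}

\begin{proof}
Normalize so that $\Ric+\nabla^2f=\frac12g$ and $R+|\nabla f|^2=f$. Then $R\ge0$ by \cite{Chen}. By \cite{CaoZhou}, $f$ is proper and grows quadratically, and the volume growth is polynomial. Integrating $\Delta f-|\nabla f|^2=n-f$ against $e^{-f}$ gives
\begin{equation}\label{e-shrinker}
\int_X(n-f)e^{-f}dV=0.
\end{equation}

The field $V=J\nabla f$ is Killing and $\iota_V\omega=-df$. Its flow preserves $\omega$ and the proper function $f$, so the closure of the flow in the isometry group is a compact torus. By averaging we find a primitive $\theta$ of $\omega$ with $L_V\theta=0$. Then $d(\theta(V))=df$. Evaluating at a minimum point of $f$, we get $\theta(V)=f-c$ with $c=\min f$.

Define $Z$ by $\iota_Z\omega=\theta$. Then $\operatorname{div}Z=n$ and $Z(f)=\theta(V)=f-c$. For $\psi\in C_c^\infty(\R)$ the field $\psi(f)Z$ has compact support, so
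$$
\int_X\big(n\psi(f)+(f-c)\psi'(f)\big)dV=0.
$$
Letting $\psi(s)$ tend to $e^{-s}$ and comparing with \eqref{e-shrinker}, we find $c=0$. So $R$ vanishes at a minimum point of $f$. The strong maximum principle for $\Delta R-\langle\nabla f,\nabla R\rangle=R-2|\Ric|^2$ gives $\Ric\equiv0$. Then $\nabla^2f=\frac12g$, and $X$ is Euclidean.
\end{proof}

We will use the following result of Bamler. See \cite[Section 2.7 and Theorem 2.46]{Bamler1}, and \cite[Sections 1, 2 and Appendix A]{Bamler2} for noncompact flows.

\begin{thm}[Bamler]\label{t-Bamler}
Let $(N^4,g(t))$, $t\le0$, be a complete Ricci flow with bounded curvature and $\inf_t\nu(g(t))>-\infty$. Then there are $t_i\to-\infty$, a complete shrinking gradient soliton $(X,g_X,f)$ on an orbifold with isolated singularities, and embeddings $\psi_i$ into $N$ of open sets exhausting the regular part of $X$, such that $|t_i|^{-1}\psi_i^*g(t_i)\to g_X$ in $C^\infty_{\rm loc}$. If $X$ is the flat $\R^4$, then $g(t)$ is flat.
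\end{thm}

The last assertion holds because the pointed Nash entropy is nonpositive, is nonincreasing in the scale, and converges to the entropy of $X$. For $X=\R^4$ it must vanish identically.

\begin{thm}\label{t-Liouville}
Let $(N,g(t))$, $t\le0$, be a complete K\"ahler-Ricci flow on a surface, with bounded curvature and $\inf_t\nu(g(t))>-\infty$. If all time slices are admissible, then $g(t)$ is flat.
\end{thm}

\begin{proof}
Let $X$ be given by Theorem \ref{t-Bamler}. Its regular part is K\"ahler and admissible. Blowing up at a singular point would give an admissible flat K\"ahler surface $(\R^4\setminus\{0\})/\Gamma$ with $\Gamma$ nontrivial. Its complex structure is parallel, so $\Gamma\subset U(2)$. This is excluded by Lemma \ref{l-cone}. Hence $X$ is smooth and its K\"ahler form is exact. By Lemma \ref{l-shrinker}, $X$ is the flat $\R^4$.
\end{proof}

\begin{cor}\label{c-estimate}
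For each $Y\ge0$ there is $\alpha(Y)\ge1$ with the following property. Let $(N,g(t))$, $t\in[\frac12,1]$, be a complete K\"ahler-Ricci flow on a surface, with bounded curvature and admissible time slices. Suppose $\mu(N,g(t),\tau)\ge-Y$ for all $t$ and all $\tau\in(0,1]$. Then $|\Rm(g(1))|\le\alpha$, and $\Vol_1B_1(x,r)\ge r^4/\alpha$ for all $x\in N$ and $r\le1$.
\end{cor}

\begin{proof}
By \cite[Section 4]{Perelman}, a ball of radius $r\le1$ on which $|\Rm|\le r^{-2}$ has volume at least $\kappa(Y)r^4$. So it is enough to bound the curvature.

If there is no bound, there are such flows $g_i$ with $S_i=\sup(t-\frac12)|\Rm(g_i)|\to\infty$. Choose $(x_i,t_i)$ so that $Q_i=|\Rm(g_i)|(x_i,t_i)$ satisfies $(t_i-\frac12)Q_i\ge\frac12S_i$. The flows $Q_ig_i(t_i+t/Q_i)$ have $|\Rm|\le4$ for $-\frac14S_i\le t\le0$ and are uniformly noncollapsed. By \cite{CGT,Hamilton}, a subsequence based at $x_i$ converges to a complete nonflat ancient solution with bounded curvature and admissible time slices. Test functions have compact support and $Q_i\to\infty$, so the limit has $\nu\ge-Y$ at each time. This contradicts Theorem \ref{t-Liouville}.
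\end{proof}

\section{A local entropy estimate}\label{s-entropy}

To use Corollary \ref{c-estimate} we must propagate an entropy bound along flows which are defined only on open subsets. Local forms of Perelman's monotonicity are due to Wang \cite{Wang}, see also \cite{Cheng,HuangPeng}. We give a direct proof of the version we need.

Let $g(t)$ be a smooth Ricci flow on $U\times[0,T]$, where $U$ is a four-manifold, not necessarily complete. For $A\ge1$ we say that the flow satisfies $(P_A)$ if for all $t\in(0,T]$,
$$
|\Rm(g(t))|\le\frac At,\qquad \Vol_tB_t(x,r)\ge\frac{r^4}A\quad\text{whenever } r\le\sqrt t,\ B_t(x,r)\Subset U.
$$
This condition is invariant under parabolic scaling and passes to open subsets. By the shrinking balls lemma \cite[Corollary 3.3]{ST1}, the curvature bound gives $b=b(A)\ge1$ such that if $B_0(x,r)\Subset U$, then
\begin{equation}\label{e-balls}
B_t(x,r-b\sqrt t)\subset B_s(x,r-b\sqrt s),\qquad 0\le s\le t\le T.
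\end{equation}
This holds in any dimension. For a complete flow it says that $d_t(x,y)+b\sqrt t$ is nondecreasing in $t$.

\begin{lma}\label{l-step}
There is $\ell_0=\ell_0(A)$ with the following property. Let $g(s)$ satisfy $(P_A)$ on $U\times[0,2]$. Let $\ell\ge\ell_0$, $0<r\le\ell^2-\ell$, $0<\sigma\le\ell^4$ and $\mu_*\le-1/\ell$. If $B_1(x,r+\ell)\Subset U$ and $\mu(B_1(x,r),g(2),\sigma)<\mu_*$, then
$$
\mu(B_1(x,r+\ell),g(1),\sigma+1)<\mu_*+\frac1\ell.
$$
\end{lma}

\begin{proof}
In this proof $C$ denotes constants depending only on $A$, and $d=d_1(x,\cdot)$. By \cite{Shi,CGT}, on $B_1(x,r+\ell-1)\times[1,2]$ the metrics are uniformly equivalent, all derivatives of the curvature are bounded, and the injectivity radius is bounded below, in terms of $A$. Using a partition of unity we find a smooth function $h$ on $B_1(x,r+\ell-2)$ with $|h-d|\le1$ and $|\nabla h|+|\nabla^2h|\le C$ for every $g(s)$, $s\in[1,2]$. Composing $h$ with a function of one variable, we get a cut-off function $0\le\eta\le1$, independent of time, with $|\nabla\eta|+|\nabla^2\eta|\le C$, such that $\eta=1$ where $d\le r+\frac\ell2$ and $\eta=0$ where $d\ge r+\frac\ell2+3$. Put
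$$
Z=\{r+\tfrac\ell2\le d\le r+\tfrac\ell2+3\}.
$$

Choose $w\in C_c^\infty(B_1(x,r))$ with $\int w^2dV_2=1$ and $\W(g(2),w,\sigma)<\mu_*$. Let $G$ be a smooth connected domain with $B_1(x,r+\ell-3)\subset G\Subset B_1(x,r+\ell-2)$. Solve
$$
-\p_su=\Delta u-Ru\ \text{ on }G\times[1,2],\qquad u|_{\p G}=0,\qquad u(2)=w^2.
$$
Then $u>0$ in $G$ for $s<2$, and $\int u\,dV_s\le1$. With $\psi=e^{h-r}$ we have
$$
-\frac d{ds}\int_Gu\psi\,dV_s=\int_G\psi\Delta u\,dV_s\le\int_Gu\Delta\psi\,dV_s\le C\int_Gu\psi\,dV_s.
$$
Hence the integral of $u$ over $\{d\ge r+\frac\ell2-2\}$ is at most $Ce^{-\ell/2}$ at each time.

For $y\in Z$ let $u^*(y)=\int_1^2\int_{B_1(y,2)}u\,dV_sds$. Since $u(2)=0$ on $B_1(y,2)$, local parabolic estimates give $u+|\nabla u|+|\nabla^2u|\le Cu^*(y)$ on $B_1(y,1)\times[1,2]$. Since $u\ge0$, Taylor's formula then gives $|\nabla u|^2\le Cu^*(y)u$ at $y$. Integrating over $y$, we obtain for $s<2$
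\begin{equation}\label{e-tail-1}
\int_Z\Big(u+|\Delta u|+\frac{|\nabla u|^2}u\Big)dV_s\le Ce^{-\ell/2}.
\end{equation}
For large $\ell$ we also have $u<1$ on $Z$, and so $|u\log u|\le\ell^3u+e^{-\ell^3}$ there. By volume comparison $\Vol_sZ\le e^{C\ell^2}$. Therefore, for large $\ell$,
\begin{equation}\label{e-tail-2}
\int_Z|u\log u|\,dV_s\le C\ell^3e^{-\ell/2}.
\end{equation}

Let $\tau=\sigma+2-s$ and
$$
v=\tau\Big(-2\Delta u+\frac{|\nabla u|^2}u+Ru\Big)-u\log u-\big(2\log(4\pi\tau)+4\big)u.
$$
By the pointwise identity in \cite[Proposition 9.1]{Perelman}, $(-\p_s-\Delta+R)v\le0$. So $\frac d{ds}\int v\eta^2dV_s\ge-\int v\Delta(\eta^2)dV_s$, and by \eqref{e-tail-1} and \eqref{e-tail-2},
\begin{equation}\label{e-v}
\int v\eta^2dV_1\le\W(g(2),w,\sigma)+C\int_1^2\!\!\int_Z|v|\,dV_sds<\mu_*+C\ell^4e^{-\ell/2}.
\end{equation}
To justify the value at $s=2$, replace $u$ by $u+\e u_0$, where $u_0$ is a solution which is positive on $\operatorname{supp}\eta\times[1,2]$. Then let $\e\to0$, using the subadditivity of $u\mapsto|\nabla u|^2/u$.

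At $s=1$ put $w_1=\eta\sqrt u$. Integration by parts in \eqref{e-W} gives
$$
\W(g(1),w_1,\sigma+1)=\int v\eta^2dV_1+\int_Zu\big(4(\sigma+1)|\nabla\eta|^2-\eta^2\log\eta^2\big)dV_1.
$$
By \eqref{e-tail-1} and \eqref{e-v}, this is less than $\mu_*+1/\ell\le0$ if $\ell_0$ is large. Finally $m=\int w_1^2dV_1$ lies in $(0,1]$, so
$$
\W\Big(g(1),\frac{w_1}{\sqrt m},\sigma+1\Big)=\frac1m\W(g(1),w_1,\sigma+1)+\log m<\mu_*+\frac1\ell.
$$
\end{proof}

We now apply this on dyadic time intervals. Near time $t$ the domain is enlarged by a multiple of $t^{1/4}$. These enlargements are summable, and they are so much larger than $\sqrt t$ that the errors are summable too.

\begin{lma}\label{l-entropy}
For $A,r\ge1$ there is $L=L(A,r)$ with the following property. Let $g(t)$ satisfy $(P_A)$ on $U\times[0,1]$, with $\nu(g(0))\ge-Y$ for some $Y\ge0$. If $B_0(x,L)\Subset U$, then
$$
\mu(B_1(x,r),g(1),\tau)\ge-Y-1\qquad\text{for all }\tau\in(0,r].
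$$
\end{lma}

\begin{proof}
Let $r_0=r+b$, $K=r_0+\ell_0+7$ and $L=r_0+6K$. For $k\ge0$ put
$$
t_k=2^{-k},\qquad r_{k+1}=r_k+Kt_{k+1}^{1/4},\qquad \ell_k=Kt_{k+1}^{-1/4}.
$$
Then $r_k<L\le K^2$ and $\sum_k1/\ell_k<6/K$. By \eqref{e-balls}, the ball $\Omega_k=B_{t_k}(x,r_k-b\sqrt{t_k})$ is contained in $B_0(x,L)$ and in $B_{t_{k+1}}(x,r_k-b\sqrt{t_{k+1}})$.

Suppose the conclusion fails for some $\tau$. We claim that
\begin{equation}\label{e-induction}
\mu(\Omega_k,g(t_k),\tau+1-t_k)<-Y-1+\sum_{j<k}\frac1{\ell_j}
\end{equation}
for all $k$. For $k=0$ this is our assumption. To pass from $k$ to $k+1$, apply Lemma \ref{l-step} to $t_{k+1}^{-1}g(t_{k+1}s)$ with $\ell=\ell_k$, with $\sigma=(\tau+1-t_k)/t_{k+1}$, and with $\Omega_{k+1}$ as the larger ball. This is allowed, because $\sigma\le K^4/t_{k+1}=\ell_k^4$ and the rescaled radius of $\Omega_{k+1}$ is at most $Lt_{k+1}^{-1/2}\le\ell_k^2$.

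On the relatively compact set $B_0(x,L)$, $\mu$ depends continuously on $\tau>0$ and on the metric in the $C^2$ topology. Letting $k\to\infty$ in \eqref{e-induction}, we get
$$
\mu(B_0(x,L),g(0),\tau+1)\le-Y-1+\frac6K<-Y,
$$
which is a contradiction.
\end{proof}

\section{Construction of the K\"ahler-Ricci flow}\label{s-flow}

In this section we prove Theorem \ref{t-intro-2}. We extend a local flow step by step, following the scheme of Hochard \cite{Hochard} and Simon and Topping \cite{ST2} in the K\"ahler form given by Lee and Tam. Fix $Y\ge0$, and let $a=2\alpha(Y+1)$, where $\alpha(\cdot)$ is the function in Corollary \ref{c-estimate}. The next lemma prevents the constants from deteriorating.

\begin{lma}\label{l-improve}
For each $A\ge1$ there is $L_1=L_1(A,Y)$ with the following property. Let $U$ be a full open set in an acyclic surface. Let $g(t)$ be a K\"ahler-Ricci flow on $U\times[0,T]$ with exact K\"ahler forms which satisfies $(P_A)$ and $\nu(g(0))\ge-Y$. If $B_0(x,L_1\sqrt T)\Subset U$, then for $0<t\le T$ and $r\le\sqrt t$,
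$$
|\Rm|(x,t)\le\frac at,\qquad\Vol_tB_t(x,r)\ge\frac{r^4}a.
$$
\end{lma}

\begin{proof}
By scaling we may take $t=T=1$. Suppose the conclusion fails for a sequence $(U_i,g_i(t),x_i)$ with $B_0(x_i,i)\Subset U_i$. By \eqref{e-balls}, $(P_A)$ and \cite{CGT,Hamilton}, a subsequence converges to a complete K\"ahler-Ricci flow $(N,g(t),x)$, $t\in(0,1]$, with $|\Rm|\le A/t$. Its time slices are admissible.

Let $t\in[\frac12,1]$, and rescale $g_i$ so that this time becomes $1$. Lemma \ref{l-entropy} applies with any fixed $r\ge2$ once $i$ is large. Hence $\mu(N,g(t),\tau)\ge-Y-1$ for $\tau\le1$. By Corollary \ref{c-estimate}, $g(1)$ satisfies the two estimates with $a/2$ in place of $a$. The curvatures at $x_i$ converge, and the ratios $r^{-4}\Vol_1B_1(x_i,r)$ converge uniformly for $r\in(0,1]$. This contradicts the choice of the sequence.
\end{proof}

The extension itself is provided by the following result of \cite{LT1}. See also \cite[proof of Lemma 3.1]{LT2}.

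\begin{lma}[Lee-Tam]\label{l-LT}
There is $\e_0\in(0,1)$ with the following property. Let $(N,h)$ be a K\"ahler surface, let $V\Subset N$ be open and let $\delta>0$. Suppose that at each $x\in V$,
$$
B_h(x,\delta)\Subset N,\quad \operatorname{inj}_h(x)\ge\delta,\quad|\Rm|\le\delta^{-2},\quad|\nabla\Rm|\le\delta^{-3}.
$$
Then on $\{x:B_h(x,3\delta)\Subset V\}$ there is a K\"ahler-Ricci flow $h(s)$, $0\le s\le\e_0\delta^2$, with $h(0)=h$, $\e_0h\le h(s)\le\e_0^{-1}h$ and $|\Rm(h(s))|\le\e_0^{-1}\delta^{-2}$.
\end{lma}

\begin{proof}[Proof of Theorem \ref{t-intro-2}]
The manifold $M$ is noncompact, and it has one end because $H^1_c(M;\Z)\cong H_3(M;\Z)=0$. So it is exhausted by compact domains $K$ for which $E=\overline{M\setminus K}$ is connected. Fix such a domain, and for $s\ge0$ put
$$
U_s=\{x\in M:\ d_0(x,E)>s\}.
$$
These sets are full and relatively compact. A K\"ahler-Ricci flow on $U_s$ starting from $g_0$ has exact K\"ahler forms. Indeed, its K\"ahler classes are restrictions of linear combinations of $[\omega_0]$ and $c_1(M)$, and $H^2(M;\R)=0$.

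Call a pair $(s,t)$ {\it good} if there is a K\"ahler-Ricci flow on $U_s\times[0,t]$ which starts from $g_0$ and satisfies $(P_a)$. By Lemma \ref{l-LT} there is a smooth flow from $g_0$ on a neighborhood of $K$ for a short time. So $(0,t_0)$ is good for all sufficiently small $t_0>0$.

We claim that there are $c>0$ and $\gamma\in(0,1)$, depending only on $Y$, such that
\begin{equation}\label{e-good}
(s,t)\text{ is good}\quad\Longrightarrow\quad(s+c\sqrt t,(1+\gamma)t)\text{ is good}.
\end{equation}
By scaling let $t=1$. Put $V=U_{s+b+3}$ and $s'=s+2b+6$, where $b=b(a)$. By \eqref{e-balls}, $B_1(x,2)\Subset U_s$ for $x\in V$, and $B_1(x,2)\Subset V$ for $x\in U_{s'}$. By $(P_a)$ and \cite{Shi,CGT}, Lemma \ref{l-LT} applies to $(U_s,g(1))$ and $V$ with some $\delta=\delta(a)\le\frac13$. So the flow extends to $U_{s'}\times[0,1+\gamma]$, where $\gamma=\e_0\delta^2$. The bounds in Lemma \ref{l-LT} show that the extended flow satisfies $(P_A)$ for some $A=A(a)$. By Lemma \ref{l-improve}, it satisfies $(P_a)$ on $U_{s'+2L_1}$. This proves \eqref{e-good}.

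Iterating \eqref{e-good} and summing a geometric series, we see that $(c'\sqrt T,T)$ is good for every $T>0$, where $c'$ depends only on $Y$. Taking $K$ large, we obtain for each $i$ a flow $g_i(t)$ on $B_0(p,i)\times[0,i]$ which starts from $g_0$ and satisfies $(P_a)$. Here $p$ is any fixed point.

By \cite[Corollary 3.2]{Chen}, the bound $a/t$ and the smoothness of $g_0$ give curvature bounds on compact subsets of $M\times[0,\infty)$ which are independent of $i$. The local derivative estimates with smooth initial data then give bounds of all orders. So a subsequence converges to a K\"ahler-Ricci flow $g(t)$ on $M\times[0,\infty)$ with $g(0)=g_0$. It is complete by \eqref{e-balls}, and it satisfies $(P_a)$. Since $g_0$ is complete, Lemma \ref{l-entropy} applies to every parabolic rescaling of $g(t)$, with every $r$. Hence $\nu(g(t))\ge-Y-1$.
\end{proof}

\section{Containment of geodesic balls}\label{s-balls}

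By \eqref{e-balls}, distances cannot decrease quickly. We now need a bound in the other direction. If $\nu(g)>-\infty$, then letting $\tau\to\infty$ in \eqref{e-W} gives
\begin{equation}\label{e-lambda}
\int\big(4|\nabla w|^2+Rw^2\big)dV\ge0
\end{equation}
for all Lipschitz functions $w$ with compact support. This limits the volume that the flow can create. The iteration below is modeled on Grigor'yan's proof of uniqueness for the heat equation \cite[Chapter 11]{Grigoryan}.

\begin{lma}\label{l-contain}
Let $g(t)$ be the flow in Theorem \ref{t-intro-2}, and suppose that $\Vol_0B_0(p,r)\le C_0r^4$ for all $r\ge1$. Then there is $D=D(a,C_0)\ge1$ such that $B_0(p,\sqrt t)\subset B_t(p,D\sqrt t)$ for all $t\ge1$.
\end{lma}

\begin{proof}
By scaling let $t=1$. Let $x_1,\dots,x_N$ be a maximal subset of $B_0(p,1)$ with $d_1(x_i,x_j)\ge2$ for $i\ne j$. The balls $B_1(x_j,2)$ cover the connected set $B_0(p,1)$, so this set has $g(1)$-diameter at most $4N$. It remains to bound $N$. Put
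$$
\rho(y,s)=\min_jd_s(y,x_j)+b\sqrt s,\qquad v(r,s)=\Vol_s\{\rho(\cdot,s)<r\}.
$$
Then $|\nabla\rho|\le1$, and $\rho$ is nondecreasing in $s$. The balls $B_1(x_j,1)$ are disjoint. Together with volume comparison this gives
\begin{equation}\label{e-N}
v(b+1,1)\ge\frac Na,\qquad v(r,s)\le Ne^{C_1r/\sqrt s}\quad(0<s\le1),
\end{equation}
where $C_1=C_1(a)$.

Let $0<t\le1$, $r>0$ and $\delta\ge\sqrt t$. Let $\eta$ be the piecewise linear function which equals $1$ up to $r+\frac\delta2$ and equals $0$ from $r+\delta$ on. For $s\in[\frac t2,t]$ put
$$
\xi=\frac{(\rho-r)_+^2}{16(2t-s)},\qquad w=\eta(\rho)e^{-\xi}.
$$
Almost everywhere we have $\p_s\eta(\rho)\le0$ and $\p_s\xi\ge4|\nabla\xi|^2$. Therefore $2w\p_sw\le-8w^2|\nabla\xi|^2$. By \eqref{e-lambda},
\begin{align*}
\frac d{ds}\int w^2dV_s&=\int\big(2w\p_sw-Rw^2\big)dV_s\le\int\big(2w\p_sw+4|\nabla w|^2\big)dV_s\\
&\le8\int e^{-2\xi}|\nabla\eta(\rho)|^2dV_s\le\frac{32}{\delta^2}\,e^{-\delta^2/(64t)}\,v(r+\delta,s).
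\end{align*}
Integrating over $[\frac t2,t]$ and using \eqref{e-N}, we get
\begin{equation}\label{e-volstep}
v(r,t)\le v\Big(r+\delta,\frac t2\Big)+32N\exp\Big(-\frac{\delta^2}{64t}+\frac{2C_1(r+\delta)}{\sqrt t}\Big).
\end{equation}

Let $K\ge b+1$. Apply \eqref{e-volstep} with $t_k=2^{-k}$, $\delta_k=Kt_k^{1/8}$, $r_0=b+1$ and $r_{k+1}=r_k+\delta_k$. Then $r_k\le14K$, and the sum of the error terms is at most
$$
32N\sum_{k\ge0}\exp\Big(-\frac{K^2}{64}t_k^{-3/4}+28C_1Kt_k^{-1/2}\Big).
$$
This is at most $N/(2a)$ if $K=K(a)$ is large. The sets $\{\rho(\cdot,t_k)<r_k\}$ lie in $B_0(p,15K)$, and on this ball $g(t_k)\to g_0$ uniformly. Hence
$$
\frac Na\le v(b+1,1)\le C_0(15K)^4+\frac N{2a},
$$
and so $N\le2aC_0(15K)^4$.
\end{proof}

\section{Determination of the complex structure}\label{s-complex}

In this section we prove Theorem \ref{t-intro-3} and then deduce the remaining results. Let $g(t)$ be as in that theorem. Write
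$$
h(t)=t^{-1}g(t),\qquad\Omega_t(r)=B_{h(t)}(p,r).
$$
For $t\ge s\ge1$ the flow has the following properties, with fixed positive constants $C_k$, $\iota$, $b$ and $D$:
\begin{enumerate}
\item[(a)] $|\nabla^k\Rm(h(t))|\le C_k$ for all $k\ge0$, and $\operatorname{inj}(h(t))\ge\iota$;
\item[(b)] the K\"ahler form of $h(t)$ is exact;
\item[(c)] $\Omega_s(r)\subset\overline{\Omega_t(D)}$ whenever $t\ge(r+b)^2s$.
\end{enumerate}
Property (a) follows from (i) and \cite{Shi,CGT}. Property (c) follows from (ii), because $\Omega_s(r)\subset B_0(p,(r+b)\sqrt s)$ by \eqref{e-balls}.

Let $\F$ be the class of all pointed, connected, complete K\"ahler-Ricci flows of dimension $n$ on the time interval $[1,\infty)$ which satisfy (a), (b), (c) with these constants. We use the notation $h(t)$, $\Omega_t(r)$ for any member of $\F$. The class is invariant under $g(t)\mapsto\lambda^{-1}g(\lambda t)$ for $\lambda\ge1$. By \cite{Hamilton} it is sequentially compact under smooth pointed convergence; note that the vanishing of periods passes to limits. By the flow equation there is $\beta>0$ with
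\begin{equation}\label{e-equiv}
(s/t)^{2\beta}h(s)\le h(t)\le(t/s)^{2\beta}h(s),\qquad t\ge s\ge1.
\end{equation}

Let $\B$ be the unit ball in $\C^n$. By (a) and \cite[Proposition 1.2]{TY}, there is $c\in(0,1)$ such that for each $x$ and each $t\ge1$ there is a holomorphic embedding $\psi$ of $\B$ with $\psi(0)=x$, $c^2g_{\C^n}\le\psi^*h(t)\le g_{\C^n}$, and
\begin{equation}\label{e-chart}
B_{h(t)}(x,c)\subset\psi(\B),\qquad c|z|\le d_{h(t)}(x,\psi(z))\le|z|.
\end{equation}

\begin{lma}\label{l-lip}
For each $r>0$ there is $C(r)\ge1$ such that for every flow in $\F$ and all $t\ge s\ge1$, we have $h(t)\le C(r)^2h(s)$ on $\Omega_s(r)$.
\end{lma}

\begin{proof}
By \eqref{e-equiv} we need only consider $t\ge(r+1+b)^2s$. Then $\Omega_s(r+1)\subset\overline{\Omega_t(D)}$. Suppose there is no such constant. Using the charts \eqref{e-chart} at time $s$, we find flows in $\F$, times $t_i$, and holomorphic maps $f_i$ from the unit disc into $\overline{\Omega_{t_i}(D)}$ with $|f_i'(0)|_{h(t_i)}\to\infty$. Brody's reparametrization and the compactness of $\F$ then give a nonconstant holomorphic map $f$ from $\C$ into a compact subset of a K\"ahler manifold with $\omega=d\theta$.

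Let $S(\varrho)$ be the area of $f$ on $\{|z|<\varrho\}$. Since $\theta$ is bounded on the image of $f$, Stokes' theorem and the Cauchy-Schwarz inequality give $S^2\le C\varrho S'$. So $(-1/S)'\ge1/(C\varrho)$ for $\varrho\ge1$. This is impossible, because $-1/S<0$.
\end{proof}

The next argument is a non-autonomous version of the construction of a limit retraction for the iterates of a holomorphic map, see \cite{Bedford}.

\begin{lma}\label{l-retract}
For every flow $(N,g(t),p)$ in $\F$ and every $x\in N$,
$$
\liminf_{t\to\infty}d_{h(t)}(p,x)=0.
$$
\end{lma}

\begin{proof}
Choose times $t_i$ with $t_{i+1}\ge(D+3+b)^2t_i$ such that $(N,h(t_i),p)$ converges to a complete K\"ahler manifold $(X,q)$ with exact K\"ahler form $\omega$. Let $\phi_i$ be the embeddings which realize the convergence, with $\phi_i(q)=p$. Let $B=B(q,D+2)$, and let $B'\subset B$ be the closed ball of radius $D+1$ about $q$. After discarding finitely many terms,
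$$
\phi_i(B)\subset\Omega_{t_i}(D+3),\qquad\overline{\Omega_{t_i}(D)}\subset\phi_i(B').
$$
By (c), for $i<j$ we obtain maps
$$
F_{ij}=\phi_j^{-1}\circ\phi_i:B\to B',\qquad F_{ij}(q)=q,\qquad F_{ik}=F_{jk}\circ F_{ij}\quad(i<j<k).
$$
They are holomorphic from $\phi_i^*J$ to $\phi_j^*J$, and their differentials are uniformly bounded by Lemma \ref{l-lip}.

Passing to subsequences, we may assume that $F_{ij}\to F_i$ as $j\to\infty$ for each $i$, and that $F_i\to F$, locally uniformly on $B$. The map $F:B\to B'$ is holomorphic for the complex structure of $X$. In the relation $F_{ik}=F_{jk}\circ F_{ij}$ let $k$, then $j$, then $i$ tend to infinity. This gives in turn
$$
F_i=F_j\circ F_{ij},\qquad F_i=F\circ F_i,\qquad F=F\circ F.
$$
So $F(B)$ is the fixed point set of $F$. It is therefore a connected compact analytic subset of $B$. If its dimension $m$ were positive, the integral of $\omega^m$ over it would be positive, whereas this integral vanishes because $\omega$ is exact. Hence $F\equiv q$, and then $F_i=F\circ F_i\equiv q$ for all $i$.

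By (c), $x=\phi_i(y)$ for some $i$ and some $y\in B'$. Since $\phi_j^{-1}(x)=F_{ij}(y)\to q$, we get $d_{h(t_j)}(p,x)\to0$.
\end{proof}

\begin{lma}\label{l-contract}
For all $r,\e>0$ there is $\Lambda\ge2$ such that for every flow in $\F$, we have $\Omega_s(r)\subset\Omega_t(\e)$ whenever $s\ge1$ and $t\ge\Lambda s$.
\end{lma}

\begin{proof}
By scaling let $s=1$. Suppose there are flows $(N_i,g_i,p_i)$ in $\F$, times $t_i\to\infty$ and points $x_i$ with
$$
d_{h_i(1)}(p_i,x_i)<r,\qquad d_{h_i(t_i)}(p_i,x_i)\ge\e.
$$
We may assume that the flows converge in $\F$ and that $x_i$ converges. By Lemma \ref{l-retract} applied to the limit, there is a fixed $s_0\ge1$ such that $d_{h_i(s_0)}(p_i,x_i)<\min\{1,\e/C(1)\}$ for large $i$. Apply Lemma \ref{l-lip} along a minimizing geodesic of $h_i(s_0)$ from $p_i$ to $x_i$. For large $i$ this gives $d_{h_i(t_i)}(p_i,x_i)<\e$, which is a contradiction.
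\end{proof}

Finally we need the solution of Bedford's conjecture.

\begin{thm}[Bera-Verma]\label{t-BV}
Let $M$ be a complex manifold, and let $\psi_j:\B\to M$, $j\ge0$, be holomorphic open embeddings whose images increase and exhaust $M$. Suppose there are $0<c_1<c_2<1$ such that the maps $f_j=\psi_{j+1}^{-1}\circ\psi_j$ satisfy $c_1|z|\le|f_j(z)|\le c_2|z|$ for all $j$ and all $z\in\B$. Then $M$ is biholomorphic to $\C^n$.
\end{thm}

Such an $M$ is the abstract basin of attraction of the sequence $(f_j)$. In \cite[Theorem 1.1]{BV} the result is stated for basins of uniformly attracting sequences of automorphisms of $\C^n$. An abstract basin is biholomorphic to one of these, by \cite{FS}; see also \cite{AAM} and \cite[Section 2]{BV}.

\begin{proof}[Proof of Theorem \ref{t-intro-3}]
Let $\Lambda$ be given by Lemma \ref{l-contract} with $r=1$ and $\e=c/2$. Put $t_j=\Lambda^j$, and let $\psi_j$ be a chart as in \eqref{e-chart} centered at $p$ at time $t_j$. Then
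$$
\psi_j(\B)\subset\Omega_{t_j}(1)\subset\Omega_{t_{j+1}}(c/2)\subset\psi_{j+1}(\tfrac12\B).
$$
So $f_j=\psi_{j+1}^{-1}\circ\psi_j$ maps $\B$ into $\frac12\B$ and fixes $0$. By the Schwarz lemma, $|f_j(z)|\le\frac12|z|$. By \eqref{e-equiv} and \eqref{e-chart},
$$
|f_j(z)|\ge d_{h(t_{j+1})}(p,\psi_j(z))\ge\Lambda^{-\beta}d_{h(t_j)}(p,\psi_j(z))\ge c\Lambda^{-\beta}|z|.
$$
By Lemma \ref{l-contract} again, each point of $M$ lies in $\Omega_{t_j}(c)\subset\psi_j(\B)$ for large $j$. Theorem \ref{t-BV} now shows that $M$ is biholomorphic to $\C^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-intro-1}]
Let $g(t)$ be the flow given by Theorem \ref{t-intro-2}. Its K\"ahler forms are exact, since $H^2(M;\R)=0$. It satisfies (i) of Theorem \ref{t-intro-3} by construction, and (ii) by Lemma \ref{l-contain}. Hence $M$ is biholomorphic to $\C^2$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c-intro-1} and \ref{c-intro-2}]
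Assume the hypotheses of Corollary \ref{c-intro-1}. Let $w\in C_c^\infty(M)$ with $\int w^2dV=1$, and put $E=\int(4|\nabla w|^2+Rw^2)dV>0$. By Jensen's inequality, the Sobolev inequality and $R\ge0$,
$$
\int w^2\log w^2\,dV\le\log\int w^4dV\le2\log(CE).
$$
Therefore
$$
\W(g_0,w,\tau)\ge\tau E-2\log(\tau E)-2\log(4\pi C)-4\ge-2\log(4\pi C)-4
$$
for all $\tau>0$, and Theorem \ref{t-intro-1} applies. The volume bound and the Sobolev inequality are preserved by bi-Lipschitz homeomorphisms, which gives the last statement of Corollary \ref{c-intro-1}.

If $\Ric\ge0$ and the volume growth is maximal, the upper volume bound follows from Bishop's theorem, and the Sobolev inequality holds, for example by \cite{Brendle}. So Corollary \ref{c-intro-2} follows from Corollary \ref{c-intro-1}.
\end{proof}

\end{document}
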